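\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,slashed,esint}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{q}[thm]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\D}{\slashed D}
\newcommand{\e}{\varepsilon}
\newcommand{\br}{\langle}
\newcommand{\kt}{\rangle}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\fI}{\mathfrak I}
\newcommand{\sE}{\mathsf E}
\DeclareMathOperator{\Vol}{Vol}
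\DeclareMathOperator{\SF}{sf}
\DeclareMathOperator{\rk}{rank}

\title{Spectral Flow and Existence of Fueter Sections on 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Y$ be any closed, oriented Riemannian 3-manifold and let $n\geq 2$. This article develops an existence theory for the Fueter sections at the boundary of the $n$-spinor Seiberg-Witten moduli space, with no hypothesis on their singular sets. An integer-valued non-linear spectral flow is constructed. It forces a Fueter section on every path from an $SU(n)$-connection to its image under a gauge transformation of non-zero degree. It also shows that, for every connection, each long interval $I$ carries at least $c_n\Vol(Y)|I|^3$ solutions of the Fueter eigenvalue problem. For $n=2$, a version for families shows that the Dirac operator of a generic metric has infinitely many branched $\Z_2$-eigenspinors, with a lower bound of the same order as Weyl's law.
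\end{abstract}

\tableofcontents

\section{Introduction}

A diverging sequence of solutions to the Seiberg-Witten equations with $n$ spinors converges after renormalization to a {\it Fueter section}: a solution of a non-linear Dirac equation with values in the centered moduli space of charge one $SU(n)$-instantons on $\R^4$, defined away from a singular set $\cZ$ \cite{HW,T2}. For $n=2$ these are the $\Z_2$-harmonic spinors of Taubes \cite{T1}. The same objects are expected to govern the bubbling of $G_2$-instantons \cite{DS}.

Much is now known about a neighborhood of a {\it given} solution with a well-behaved singular set. Doan-Walpuski \cite{DW1} treated the case $\cZ=\emptyset$. For $n=2$ and $\cZ$ a smooth link, Takahashi \cite{Tak} and Parker \cite{P2} developed the deformation theory, and Parker constructed model solutions \cite{P1} and glued them to obtain monopoles \cite{P3}. Less is known about when solutions exist. The available results use special geometry \cite{Doan,Wil}, or produce a solution for some metric and connection that cannot be prescribed \cite{DW2,HP}.

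For the linear Dirac operator, existence is supplied by the spectral theorem and by spectral flow \cite{APS}. Donaldson and Segal \cite{DS} suggested that the Fueter equation should have a non-linear counterpart of spectral flow. This raises the following question.

\begin{q}\label{question}
{\it Does the Fueter equation have a spectrum and a spectral flow on an arbitrary closed Riemannian 3-manifold?}
\end{q}

\noindent A direct count of solutions is not available, because their singular sets are not known to be regular enough for a Fredholm theory, even generically. This article gives an affirmative answer to Question \ref{question} by a method that never uses the regularity of $\cZ$.

\subsection{Main Results}

Let $(Y,g)$ be a closed, connected, oriented Riemannian 3-manifold, and $S$ the spinor bundle of a spin structure, with Clifford multiplication $\gamma$. Let $E=Y\times\C^n$ for $n\geq2$, and let $B$ be an $SU(n)$-connection on $E$. For a real 1-form $a$, set $\D_a=\D_B+i\gamma(a)$ on $S\otimes E$. Inner products are real, and the moment map is the 1-form defined by $\br\mu(\Psi),a\kt=\frac12\br i\gamma(a)\Psi,\Psi\kt$. A {\bf monopole with eigenvalue $\lambda$} is a solution of
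\begin{equation}\label{SW}
\D_a\Psi=\lambda\Psi,\qquad \star da+\mu(\Psi)=0.
\end{equation}

\begin{defn}\label{eigendef}
A {\bf Fueter eigensection} for $B$ with eigenvalue $\lambda\in\R$ consists of a closed set $\cZ\subsetneq Y$, a Hermitian line bundle $L$ with connection $A$ over $Y\setminus\cZ$, and a smooth nowhere-vanishing section $\Phi$ of $S\otimes E\otimes L$ such that
$$\D_A\Phi=\lambda\Phi,\qquad \mu(\Phi)=0,\qquad \|\Phi\|_{L^2}=1,\qquad \nabla_A\Phi\in L^2,$$
and such that $|\Phi|$, extended by zero, is H\"older continuous on $Y$. It is a {\bf Fueter section} if $\lambda=0$, and {\bf singular} if $\cZ\neq\emptyset$. It is a {\bf limit of monopoles} if there are solutions of (\ref{SW}) with $\lambda_i\to\lambda$ and $\|\Psi_i\|_{L^2}\to\infty$ such that $\Psi_i\Psi_i^*/\|\Psi_i\|_{L^2}^2\to\Phi\Phi^*$ uniformly on $Y$.
\end{defn}

Call $p=(B,\lambda)$ {\bf regular} if $B$ has no eigensection with eigenvalue $\lambda$. Write $p_0<p_1$ if the bundle endomorphism $(\D_{B_0}-\lambda_0)-(\D_{B_1}-\lambda_1)$ is positive definite. The degree of $u:Y\to SU(n)$ is the pullback of a generator of $H^3(SU(n);\Z)$, whose sign is fixed in Proposition \ref{hprops}.

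\begin{thm}\label{maina}
There is an integer-valued function $\SF$ on the set of regular pairs such that
\begin{enumerate}
\item[(i)] $\SF$ is locally constant,
\item[(ii)] $\SF(p_0)\leq\SF(p_1)$ if $p_0<p_1$,
\item[(iii)] $\SF(u\cdot B,\lambda)=\SF(B,\lambda)+\deg u$.
\end{enumerate}
In particular, if $\deg u\neq0$ then every path from $B$ to $u\cdot B$ contains a connection that admits a Fueter section.
\end{thm}

For a compact interval $I$, let $N(I)\in\mathbb N\cup\{\infty\}$ be the number of distinct pairs $(\lambda,|\Phi|)$ that come from eigensections with $\lambda\in I$. Counting only the function $|\Phi|$ ensures that the symmetries of $B$ do not inflate this number.

\begin{thm}\label{mainb}
There is a universal $c>0$ with the following property. For every $(Y,g,B)$ and every sufficiently long interval $I$,
$$N(I)\ \geq\ \frac cn\Vol(Y)\,|I|^3.$$
If $N(I)$ is finite, then $I$ contains at least this many distinct eigenvalues of eigensections that are limits of monopoles.
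\end{thm}

For $n\geq3$ and general $B$, the equation has no linear solutions. For $n=2$ it does. In that case $S\otimes E$ is the complexification of a real bundle $S^{\rm Re}$, and $\mu^{-1}(0)=U(1)\cdot S^{\rm Re}$. An eigensection is then a {\bf $\Z_2$-eigenspinor}, i.e.\ a section of $S^{\rm Re}\otimes\ell$ for a Euclidean line bundle $\ell\to Y\setminus\cZ$ \cite[Section 2]{P1}. It is {\bf branched} if $\ell$ does not extend to $Y$. Otherwise it extends to a classical eigenspinor for some spin structure. The third result separates the new solutions from the classical ones. Let $N_{\rm sing}(I)$ be the count restricted to singular eigensections.

\begin{thm}\label{mainc}
Let $n=2$ and let $B$ be diagonal, for example the product connection. There is a universal $c>0$ such that for every $(Y,g)$ and all real $s_0<s_1$,
$$\liminf_{\Lambda\to\infty}\ \Lambda^{-3}N_{\rm sing}([s_0\Lambda,s_1\Lambda])\ \geq\ c\Vol(Y)(s_1-s_0)^3.$$
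\end{thm}

\begin{cor}\label{maind}
Let $Y$ be any closed, connected, oriented 3-manifold. For a residual set of metrics in each conformal class (in the $C^k$-topology, $k\geq1$), the spin Dirac operator has infinitely many branched $\Z_2$-eigenspinors. At least $c\Vol(Y)\Lambda^3$ of them have eigenvalue in $(0,\Lambda]$ once $\Lambda$ is large.
\end{cor}

\begin{rem}\label{taubesrem}
For $n=2$, the spinor $e^{-\lambda t}\Phi$ is $\Z_2$-harmonic on $(0,1)\times Y$. By \cite[Theorem 1.3]{T1}, the zero set of such a spinor has Hausdorff codimension at least 2. Thus $\cZ$ has dimension at most 1. For $n\geq3$ the size of $\cZ$ is neither needed nor estimated here.
\end{rem}

\begin{rem}
These results do not show that the spectrum is discrete, or that a generic parameter is regular. For a special metric, the solutions in Theorem \ref{mainc} might be classical eigenspinors with zeros. The function $\SF$ is monotone, so it is not the signed count of Fueter sections required for the weights in \cite{DS}.
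\end{rem}

\subsection{Motivation for Approach}

\noindent{\it 1.2.1. A Fr\o yshov invariant.} For regular $p$, the trajectories of the Seiberg-Witten gradient flow form a compact set. They therefore have an $S^1$-equivariant Conley index as in Manolescu's work \cite{Man}, and $\SF$ is its Fr\o yshov invariant \cite{Fro}. When $b_1(Y)>0$ we work over the Picard torus with a spectral section, as Sasahira-Stoffregen do \cite{SS}. Such a section need not exist, but it always exists after pulling back to a nilmanifold. Floer theory for the Fueter equation with flat targets was developed in \cite{HNS}.

\medskip
\noindent{\it 1.2.2. Counting eigenvalues.} A gauge transformation of degree $d$ can be chosen with derivative $O(d^{1/3})$. Vafa and Witten \cite{VW} used this to bound linear eigenvalues, and by (ii) and (iii) their argument makes $\SF$ grow cubically in $\lambda$. The jump at one eigenvalue is bounded by a Lusternik-Schnirelmann argument as in \cite{FR}. To isolate the jump, we let $\lambda$ increase with $\|\Psi\|_{L^2}$, as one changes the slope of a Hamiltonian in symplectic homology \cite{Vit}.

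\medskip
\noindent{\it 1.2.3. Discounting the linear solutions.} For $n=2$ the classical eigenvalues also grow cubically, and could account for all the growth. We therefore twist $E$ over $\CP^j$ by the circle of symmetries of $B$. This multiplies the growth by $j+1$. The contribution of a nowhere-vanishing eigenspinor stays bounded, because the circle acts on it with finite stabilizer. The essential point is that the Vafa-Witten gauge transformations can be built over $\CP^j$ with a constant independent of $j$.

\subsection{Outline}

Section \ref{sec2} introduces the flow, and Section \ref{sec3} proves the compactness theorem that it requires. Section \ref{sec4} constructs finite-dimensional approximations, and Section \ref{sec5} defines the spectral flow. Section \ref{sec6} estimates its jumps. Section \ref{sec7} constructs the gauge transformations, and Section \ref{sec8} concludes the proofs.

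\section{The Seiberg-Witten Flow}\label{sec2}

Throughout, $\|\cdot\|$ is the $L^2(Y)$-norm, $\Delta=-d^\star d$, and $\gamma_1\gamma_2\gamma_3=1$ in an oriented orthonormal frame. Cohomology is \v Cech cohomology with rational coefficients.

\subsection{The Configuration Space}

Let $b=b_1(Y)$. The based harmonic maps $Y\to U(1)$ form a lattice $\Gamma$ of gauge transformations. Dividing $\{\text{harmonic 1-forms}\}\times L^2(S\otimes E)$ by $\Gamma$ gives a flat Hilbert bundle over the Picard torus $J$. Let $x_1,\dots,x_b$ be a basis of $H^1(J;\Z)$, and let $\widehat J\to J$ be the principal torus bundle with Chern classes $x_kx_l$ for $k<l$. Fix a connection on it.

Fix $j\geq0$. The circle $T=\{{\rm diag}(\zeta,\zeta^{-1},1,\dots,1)\}$ acts on $E$, and on $S^{2j+1}$ by multiplication by $\zeta$. Pulling back to $\widehat J$ and forming the associated bundle gives a Hilbert bundle
$$\cH\longrightarrow X=\CP^j\times\widehat J.$$
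Constant gauge transformations define an action of $S^1$ on its fibers. Set
$$R=H^*_{S^1}(X)=H^*(X)[U],\qquad \beta=\dim H^*(X)\geq j+1.$$
From now on $B$ denotes a $T$-equivariant family of connections $B_\theta$ for $\theta\in S^{2j+1}$. Regularity and the relation $<$ are required for every $\theta$. When $j=0$, a family is a single connection. When $n=2$, a diagonal connection defines a constant family for every $j$.

The configuration space is the product of $\cH$ with the coexact $L^2$ 1-forms. We write its points as $(a,\Psi)$, where $a$ is coclosed and its harmonic part represents the point of $J$. A set is {\bf bounded} if $\Psi$ and the coexact part of $a$ are bounded in $L^2$.

\subsection{The Weitzenb\"ock Formula}

A {\bf cutoff} $K$ is a compactly supported function of the Hodge Laplacian, with values in $[0,1]$ and equal to 1 at zero. When a cutoff is used, $a$ is restricted to a finite sum of eigenspaces containing the coclosed forms in the range of $K$. We write $K\to1$ if the function equals 1 on intervals exhausting $[0,\infty)$. We also allow $K=1$.

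Let $\lambda(r)$ be a smooth function, constant for large $r$, and define
$$\cL(a,\Psi)=\tfrac12\br\star da,a\kt_{L^2}+\tfrac12\br\D_{Ka}\Psi,\Psi\kt_{L^2}-\tfrac12\int_0^{\|\Psi\|^2}\lambda(r)\,dr.$$
With $\lambda=\lambda(\|\Psi\|^2)$, the flow is
\begin{equation}\label{flow}
\dot a-d\alpha+\star da+K\mu(\Psi)=0,\qquad \dot\Psi+i(K\alpha)\Psi+(\D_{Ka}-\lambda)\Psi=0.
\end{equation}
Here $\alpha$ is the function of mean zero such that $d\alpha$ is the exact part of $K\mu(\Psi)$. The point of $\CP^j$ is constant, and the path in $J$ is lifted horizontally to $\widehat J$. A {\bf trajectory} is a solution in $L^{1,2}_{loc}(\R\times Y)$ with bounded image. For $K=1$, the stationary points are the monopoles (\ref{SW}).

Set $\cG^2=\|\star da+K\mu(\Psi)\|^2+\|(\D_{Ka}-\lambda)\Psi\|^2$. Since $\cL$ is gauge invariant, solutions satisfy
\begin{equation}\label{energy}
\tfrac d{dt}\cL=-\cG^2,\qquad \big|\tfrac d{dt}\|\Psi\|\big|\leq\cG,\qquad \|\dot a\|^2+\|d\alpha\|^2\leq\cG^2.
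\end{equation}
The Weitzenb\"ock formula reads
\begin{equation}\label{W3}
\D_a^2=\nabla_a^\star\nabla_a+\mathcal R-i\gamma(\star da),
\end{equation}
where $\mathcal R$ comes from the curvatures of $g$ and $B$. The cross terms $\mp2\br\star da,K\mu\kt$ in $\|\D_{Ka}\Psi\|^2$ and $\|\star da+K\mu\|^2$ therefore cancel. Hence, with $C$ independent of $K$,
\begin{equation}\label{coercive}
\|\nabla_{Ka}\Psi\|^2+\|da\|^2+\|K\mu(\Psi)\|^2\leq2\cG^2+C\|\Psi\|^2.
\end{equation}
For $K=1$, let $\nabla$ denote the covariant derivative on $\R\times Y$ with connection form $i(a+\alpha\,dt)$. The spinor $\widetilde\Psi=e^{-\int_0^t\lambda}\Psi$ solves $(\nabla_t+\D_a)\widetilde\Psi=0$. Applying $-\nabla_t+\D_a$ gives $\nabla^\star\nabla\widetilde\Psi+i\gamma(\mu(\Psi))\widetilde\Psi=O(|\widetilde\Psi|)$, and so
\begin{equation}\label{W4}
\tfrac12\Delta|\widetilde\Psi|^2=|\nabla\widetilde\Psi|^2+2\br\mu(\Psi),\mu(\widetilde\Psi)\kt+O(|\widetilde\Psi|^2).
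\end{equation}

We also need an {\bf interpolating flow} for pairs $p_0<p_1$. Add a coordinate $\tau\in[-1,2]$ with $\dot\tau=\tau(1-\tau)$. Use the pair $p_0+\chi(\tau)(p_1-p_0)$ in (\ref{flow}), where $\chi$ is non-decreasing, equal to 0 for $\tau\leq\frac13$, and equal to 1 for $\tau\geq\frac23$. The only change to the formulas above is that
\begin{equation}\label{energy2}
\tfrac d{dt}\cL\leq-\cG^2-c\,\|\Psi\|^2\,\tfrac d{dt}\chi(\tau)\qquad\text{for some }c>0.
\end{equation}

\subsection{Removing the Cutoff}

\begin{lm}\label{removeK}
Fix a bounded set. The trajectories with $K=1$ in this set are smooth, with uniform bounds on all derivatives modulo $\Gamma$. Any sequence of trajectories in it with $K\to1$ has a subsequence converging in $C^0_{loc}(\R;L^2)$ to a trajectory with $K=1$.
\end{lm}

\begin{proof}
For a cutoff $K$, the coefficients of the equation for $\Psi$ are bounded in $C^\infty(Y)$. Each trajectory is therefore bounded in all Sobolev norms on $Y$, and $\cL$ is bounded along it. Thus $\cG\to0$ along some times $t\to\pm\infty$. At these times (\ref{coercive}) bounds $|\cL|$ independently of $K$, so $\int\cG^2dt\leq C$.

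Work on a compact time interval. By (\ref{energy}) and (\ref{coercive}), $a$ and $|\Psi|$ are bounded in $L^{1,2}$, hence in $L^4$ and $L^\infty_tL^3$, and $\alpha$ and $K\alpha$ are bounded in $L^2_tL^6$. It follows that $\Psi$ is bounded in $L^{1,2}$. This space embeds compactly in $C^0_tL^2$, and any limit solves (\ref{flow}) with $K=1$.

For such a solution, $\mu\in L^\infty_tL^{3/2}$ gives $\alpha\in L^\infty_tL^3\cap L^2_tL^6\subset L^4$. So $\Psi$ solves a four-dimensional Dirac equation with $L^4$ coefficients. These are small on small balls, which gives $\Psi\in L^p_{loc}$ for all $p<\infty$. Elliptic bootstrapping for $d^\star+d^+$ and the Dirac operator now gives smoothness. Finally, (\ref{W4}) bounds $\sup|\Psi|$ in terms of the $L^2$-norm, and the same bootstrap gives uniform bounds.
\end{proof}

\section{Compactness}\label{sec3}

For $\lambda=0$ and closed manifolds, compactness theorems were proved in \cite{HW,T2}. We need a version on a finite cylinder with an eigenvalue. It is proved here by the classical harmonic approximation method of partial regularity theory.

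\begin{prop}\label{compactness}
Let $(a_i,\Psi_i)$ be smooth solutions of (\ref{flow}) with $K=1$ on $[-3,3]\times Y$, for $t$-independent connections $B_i\to B$ and functions $\lambda_i(t)$ converging uniformly to a constant $\lambda$. Suppose that
$$\e_i=\|\Psi_i(0)\|^{-1}\to0\qquad\text{and}\qquad\e_i^2\int_{-3}^3\cG^2dt\to0.$$
Then a subsequence of $\e_i^2\Psi_i\Psi_i^*|_{t=0}$ converges uniformly to $\Phi\Phi^*$, where $\Phi$ is an eigensection for $B$ with eigenvalue $\lambda$. If the solutions are stationary, then also $\e_i^2\br\star da_i,a_i\kt_{L^2}\to0$.
\end{prop}

Set $\kappa_i=e^{2\int_0^t\lambda_i}$, which is uniformly Lipschitz and bounded above and below, and
$$\Phi_i=\e_i\kappa_i^{-1/2}\Psi_i,\qquad P_i=\Phi_i\Phi_i^*,\qquad w_i=|\Phi_i|^2,\qquad e_i=|\nabla\Phi_i|^2+2\kappa_i\e_i^{-2}|\mu(\Phi_i)|^2.$$
Then $\Phi_i$ is harmonic on the cylinder. The self-dual part of $F_i=d(a_i+\alpha_idt)$ corresponds to $-\kappa_i\e_i^{-2}\mu(\Phi_i)$, and (\ref{W4}) becomes
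\begin{equation}\label{subharm}
\tfrac12\Delta w_i=e_i+O(w_i).
\end{equation}
By (\ref{energy}), $\e_i\|\Psi_i(t)\|\to1$ uniformly. So on $[-2,2]\times Y$, the quantities $\sup w_i$, $\int e_i$ and $\e_i^2\int|F_i|^2$ are bounded, by (\ref{subharm}) and (\ref{coercive}). Pass to a subsequence such that $P_i\to P$ in $L^2$.

\subsection{Regularity Away from the Singular Set}

\begin{lm}\label{epsreg}
There are $\delta,\nu,C>0$ with the following property. Let $x\in[-1,1]\times Y$, $r\leq\delta$ and $M>0$. Suppose that for all large $i$,
$$\sup_{B_{2r}(x)}w_i\leq M\qquad\text{and}\qquad\fint_{B_{2r}(x)}w_i\geq(1-\delta)M.$$
Then on $B_{r/2}(x)$ one has $P_i\to P$ uniformly, ${\rm tr}\,P\geq M/2$, and $[P]_{C^{0,\nu}}\leq CMr^{-\nu}$.
\end{lm}

\begin{proof}
Rescale so that $M=r=1$. This multiplies $\e_i$ by a constant. We omit the index $i$ in Steps 1 and 2.

\medskip\noindent{\bf Step 1: Linear algebra.} Trivialize $S\otimes E$ so that Clifford multiplication is constant, and let $\mathbb H$ be the span of $1,\gamma_1,\gamma_2,\gamma_3$. Let $p\in\mu^{-1}(0)$ with $\frac12\leq|p|\leq2$. For $|\Phi|\leq1$, the function $d_p=|\Phi\Phi^*-pp^*|$ is comparable to the distance from $\Phi$ to the circle $U(1)p$.

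The differential of $\Phi\mapsto\Phi\Phi^*$ at $p$ has kernel $\R\,ip$. So for each real-linear map $l$ with $l(ip)=0$, there is an affine function $\hat l$ of $\Phi\Phi^*$ that vanishes at $p$ and has differential $l$ there. It can be chosen linearly in $l$. If $\zeta p$ is a nearest point of the circle to $\Phi$, then
\begin{equation}\label{lhat}
d\hat l_\Phi(\dot\Phi)=l(\zeta^{-1}\dot\Phi)+O(d_p|\dot\Phi|).
\end{equation}
Let $\pi$ be the orthogonal projection to $T_p=(\mathbb H\,ip)^\perp$, and put $\xi=\hat\pi$. The projection $\pi$ commutes with $\mathbb H$. The gradients of the components of $\mu$ are $i\gamma_kp$, so $(\xi,\mu)$ are coordinates on $\C^{2n}/U(1)$ near $p$.

\medskip\noindent{\bf Step 2: Energy decay.} Consider a solution on a unit ball on which the metric and background connection are within $\sigma$ of the flat ones in $C^2$. Assume $|\Phi|\leq1$ and $\fint w\geq\frac12$. Put
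$$\sE(s)=s^{-2}\int_{B_s}e+(\sigma s)^{1/2},\qquad\sE=\sE(1),$$
so that $\sigma\leq\sE^2$. We claim that there are $\vartheta,\eta>0$ such that
\begin{equation}\label{decay}
\sE,\e\leq\eta\quad\Longrightarrow\quad\sE(\vartheta)\leq\tfrac12\sE.
\end{equation}

The Sobolev-Poincar\'e inequality for $\Phi\Phi^*$, together with $\int|\mu|^2\leq C\e^2\sE$, gives $p\in\mu^{-1}(0)$ with $\|d_p\|^2_{L^4}\leq C\sE$. Let $\slashed\partial=\partial_0+\sum\gamma_k\partial_k$. The Dirac equation and (\ref{lhat}) give
$$|\slashed\partial\xi|\leq Cd_p|\nabla\Phi|+C\sigma(1+|\nabla\Phi|),\qquad\text{so}\qquad\|\slashed\partial\xi\|_{L^{4/3}}\leq C\sE.$$
Convolution with the fundamental solution maps $L^{4/3}$ to $L^2$. Thus $\xi$ is within $C\sE$ of a harmonic function in $L^2$, and there is a constant $\xi_0$ with $|\xi_0|^2\leq C\sE$ and
$$\fint_{B_{2\vartheta}}|\xi-\xi_0|^2\leq C\vartheta^2\sE+C_\vartheta\sE^2.$$
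Let $p'\in\mu^{-1}(0)$ have coordinates $(\xi_0,0)$. Then $d_{p'}\leq C(|\xi-\xi_0|+|\mu|+d_p^2)$, where the last term accounts for values outside the chart. Hence
\begin{equation}\label{excess}
\fint_{B_{2\vartheta}}d_{p'}^2\leq C\vartheta^2\sE+C_\vartheta(\sE+\e^2)\sE.
\end{equation}

The Dirac equation can be written $\nabla_k\Phi=\sum_{m\neq k}\gamma_{km}\nabla_m\Phi$, where $\gamma_{km}=-\gamma_{mk}\in\{\pm\gamma_1,\pm\gamma_2,\pm\gamma_3\}$. The functional $l_{km}=\br\gamma_{km}\,\cdot\,,p'\kt$ annihilates $ip'$ because $\mu(p')=0$. By (\ref{lhat}) at $p'$,
$$\tfrac12\partial_kw=\sum_m\partial_m\hat l_{km}+O\big(d_{p'}|\nabla\Phi|+\sigma(1+|\nabla\Phi|)\big).$$
The first term on the right is divergence-free by antisymmetry. Testing (\ref{subharm}) against the square of a cut-off function therefore gives
$$\int_{B_\vartheta}e\leq C\vartheta^{-2}\int_{B_{2\vartheta}}d_{p'}^2+C_\vartheta\sigma.$$
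With (\ref{excess}), this yields $\sE(\vartheta)\leq\big(C\vartheta^2+\vartheta^{1/2}+C_\vartheta(\sE+\e^2)\big)\sE$. Choosing $\vartheta$ and then $\eta$ proves (\ref{decay}).

\medskip\noindent{\bf Step 3: Iteration.} Under the hypotheses of the lemma $\sigma\leq C\delta$, and (\ref{subharm}) gives $\int_{B_1}e_i\leq C\delta$. Iterate (\ref{decay}) about any point of $\overline B_{3/4}$. For some $\nu>0$ this gives
$$\sE(s)\leq C\delta^{1/2}s^{2\nu}\qquad\text{for }\e_i\leq s\leq\tfrac14.$$
The averages of $P_i$ over consecutive balls differ by at most $C\sE(s)^{1/2}$. So for small $\delta$ the condition $\fint w_i\geq\frac12$ persists during the iteration. The claimed bounds on $P$ follow from Morrey's lemma. Moreover, if $x_i\to x'$ then $\fint_{B_{\e_i}(x_i)}|P_i-P(x')|^2\to0$. For uniform convergence it remains to prove equicontinuity at scale $\e_i$.

\medskip\noindent{\bf Step 4: The last scale.} Let $m_i(y)=\|F_i\|_{L^2(B_{\e_i}(y))}$, which is scale invariant and at most $C/\e_i$. Suppose that $m_i(x_i)\to\infty$ for some $x_i\in B_{2/3}$. Let $y_i$ maximize $m_i(y)e^{-|y-x_i|/\e_i}$ on $\overline B_{3/4}$. Then $|y_i-x_i|\to0$, $m_i(y_i)\to\infty$, and $\|F_i\|_{L^2(B_{2\e_i}(y_i))}\leq Cm_i(y_i)$.

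Dilate this ball to radius 2. Then $\nabla\Phi_i$ is bounded in $L^2$, $dF_i=0$, and $|d^\star F_i|=2|d^\star F_i^+|\leq C(1+|\nabla\Phi_i|)$. So a subsequence of $F_i/m_i(y_i)$ converges in $L^2(B_1)$ to a non-zero limit. On the other hand,
$$w_iF_i=d\br i\Phi_i,\nabla\Phi_i\kt+O(1+|\nabla\Phi_i|^2),$$
and $w_i$ converges in $L^2(B_1)$ to a positive constant. The limit must then vanish, a contradiction.

Thus $m_i$ is bounded on $B_{2/3}$. At scale $\e_i$ the curvature is bounded in $L^2$ and its self-dual part in $L^\infty$. In a Coulomb gauge, the connection and then $\Phi_i$ are bounded in $L^{1,p}_{loc}$ for every $p<\infty$. This gives equicontinuity.
\end{proof}

\subsection{The Limit}

\begin{proof}[Proof of Proposition \ref{compactness}]
By (\ref{subharm}),
\begin{equation}\label{meanvalue}
w_i(x)\leq\fint_{B_r(x)}w_i+Cr^2\sup_{B_r(x)}w_i.
\end{equation}
Let $w(x)=\lim_{r\to0}\operatorname{ess\,sup}_{B_r(x)}{\rm tr}\,P$. Then (\ref{meanvalue}) shows that $\fint_{B_r(x)}{\rm tr}\,P\to w(x)$ as $r\to0$, and that $\limsup w_i(x_i)\leq w(x)$ whenever $x_i\to x$. If $w(x)=0$, then $P_i(x_i)\to0$. If $w(x)>0$, then Lemma \ref{epsreg} applies for small $r$ with $M=(1+\delta/2)w(x)$. Hence $P$ is continuous and $P_i\to P$ uniformly on $[-1,1]\times Y$.

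For H\"older continuity, fix $x$ and let $M(s)=\sup_{B_s(x)}w$. Fix $\eta\ll\delta$, and choose $k$ with $(1-\eta)^k\leq\frac12$. For small $r$, either $M(\eta^kr)\leq\frac12M(r)$, or $M(\eta s)>(1-\eta)M(s)$ for some $s\in[\eta^kr,r]$. In the second case, apply (\ref{meanvalue}) at a maximum point in $\overline B_{\eta s}(x)$. It shows that the hypotheses of Lemma \ref{epsreg} hold on $B_{s/4}(x)$ with $M=(1+\eta)M(s)$. Iterating this alternative gives power decay of the oscillation of $P$, uniformly in $x$.

Since $\partial_t(\kappa_iP_i)\to0$ in $L^2$, we have $P(t)=e^{-2\lambda t}P(0)$. Let $\cZ$ be the zero set of $P(0)$. Off $\cZ$, the rank one endomorphism $P(0)$ determines a line bundle $L$ and a section $\Phi$ with $P(0)=\Phi\Phi^*$. It satisfies $\mu(\Phi)=0$ and $\|\Phi\|=1$.

Near a point where $\Phi=p\neq0$, fix the gauge by requiring the Hermitian product of $\Phi_i$ with $p$ to be positive. In this gauge $\Phi_i$ converges uniformly, and the connection form is bounded by $C(1+|\nabla\Phi_i|)$, hence in $L^2$. Taking weak limits at almost any time gives $\D_A\Phi=\lambda\Phi$ with $A\in L^2_{loc}$, and $\nabla_A\Phi\in L^2(Y\setminus\cZ)$. Projecting this equation to $T_\Phi$ eliminates $A$. It leaves a quasilinear elliptic system for the continuous $L^{1,2}$ function $\xi$, which is therefore smooth. The Dirac equation then determines $A$ smoothly.

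Finally, suppose the solutions are stationary, and let $f$ be a weak $L^2$-limit of $\e_ida_i$. The local gauges above show that $f=0$ off $\cZ$. At a density point of $\cZ$, (\ref{meanvalue}) gives $M(r/2)=o(M(r))$ unless $M(r)=0$, so $w$ vanishes to infinite order. Since $\e_i^2|da_i|^2\leq Ce_i$, (\ref{subharm}) gives $\fint_{B_r}|f|^2\leq Cr^{-2}M(2r)\to0$ there. So $f=0$. The coexact part of $\e_ia_i$ then tends to zero in $L^2$, which proves the last assertion.
\end{proof}

\section{Finite-Dimensional Approximation}\label{sec4}

With a cutoff, the flows above have the form
\begin{equation}\label{abstract}
\dot z=v(z,\Psi),\qquad\nabla_t\Psi=-\D\Psi+q(z,\Psi).
\end{equation}
Here $z$ lies in the product of $X$ with a finite-dimensional vector space, $\nabla$ is the unitary connection on $\cH$, and $\D$ is the family of Dirac operators over $X$ defined by the product connection on $E$. The maps $v,q$ are equivariant, and bounded and Lipschitz on bounded subsets of $L^2$.

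\subsection{Polarizations}

A {\bf polarization} is a smooth family $\Pi$ of pseudodifferential orthogonal projections on $\cH$ with the same principal symbol as the positive spectral projection of $\D$. Write $\cH^+\oplus\cH^-$ for the resulting splitting.

\begin{lm}
A polarization exists.
\end{lm}

\begin{proof}
It suffices to find one over $\widehat J$ for $S$ in place of $S\otimes E$, and take $n$ copies. By Melrose-Piazza \cite[Proposition 1]{MP}, a family of Dirac operators has a spectral section if its index in $K^1$ vanishes. The ring $K^*(J)$ is an exterior algebra on $b$ odd generators. The linear part of the index is the spectral flow around loops in $J$, which is zero because the $\text{Spin}^c$ structure is torsion. Every other term is divisible by a product of two generators. Up to sign, this product is the reduced class of the line bundle with Chern class $x_kx_l$, which is trivial on $\widehat J$.
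\end{proof}

An {\bf exhaustion} is a sequence $W_m=W_m^+\oplus W_m^-$ of smooth finite rank subbundles $W_m^\pm\subset\cH^\pm$, consisting of smooth spinors, such that every smooth section of $\cH$ is a limit in $C^1(X;L^{1,2})$ of sections of $W_m$. Exhaustions exist: take finitely many sections from a dense sequence, and perturb them to be pointwise independent. If $\pi_m$ is the projection to $W_m$, the {\bf approximate flow} on $W_m$ is
$$\dot z=v,\qquad\pi_m\nabla_t\Psi=\pi_m(-\D\Psi+q).$$

\begin{lm}\label{galerkin}
A bounded sequence of approximate trajectories with $m\to\infty$ has a subsequence converging in $C^0_{loc}(\R;L^2)$ to a trajectory of (\ref{abstract}).
\end{lm}

\begin{proof}
The projection $\Pi$ preserves $W_m$, and the operators $\nabla\Pi$ and $[\D,\Pi]$ are bounded. Differentiating $\br\Pi\Psi,\Psi\kt$ and $\br(1-\Pi)\Psi,\Psi\kt$ therefore gives
\begin{equation}\label{pm}
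\pm\tfrac d{dt}\|\Psi^\pm\|^2\leq-c\|\Psi^\pm\|^2_{L^{1/2,2}}+C.
\end{equation}
No derivative of $\pi_m$ appears. For a section $\phi$ of $W_m$,
\begin{equation}\label{test}
\tfrac d{dt}\br\Psi,\phi\kt=\br\Psi,\nabla_t\phi-\D\phi\kt+\br q,\phi\kt.
\end{equation}
The paths $z_m$ are uniformly Lipschitz. By (\ref{test}), a subsequence of $\Psi_m$ converges weakly, locally uniformly in $t$. By (\ref{pm}) it is bounded in $L^2_{loc}(\R;L^{1/2,2})$, so it converges strongly in $L^2_{loc}$. The limit is a bounded weak solution of (\ref{abstract}), hence a trajectory by elliptic regularity. The functions $\pm\|\Psi_m^\pm\|^2-Ct$ are monotone and converge in $L^1_{loc}$ to continuous functions. So they converge locally uniformly, and the convergence of $\Psi_m$ is strong and locally uniform.
\end{proof}

\subsection{The Conley Index}

A closed, bounded, $S^1$-invariant set $\cU$ is {\bf isolating} if every trajectory in $\cU$ lies in its interior. By Lemmas \ref{removeK} and \ref{galerkin}, a set that is isolating for $K=1$ is isolating for $K$ near 1, and then for the approximate flow with $m$ large. This holds uniformly in compact families.

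Let $CH^*(\cU)$ be the $S^1$-equivariant cohomology of an index pair for the approximate flow \cite{Con,Flo}, and $\overline{CH}{}^*(\cU)$ that of its fixed set $\{\Psi=0\}$. Both are $R$-modules. The flow (\ref{flow}) on the fixed set is $\dot a=-\star da$. So if $\cU$ contains its stationary set $X$, then $\overline{CH}{}^*(\cU)\simeq R$. The image of the restriction map $CH^*\to\overline{CH}{}^*$ is then an ideal $\fI\subset R$. It has finite codimension, because the action is free off the fixed set. Define
\begin{equation}\label{hdef}
h(\cU)=\dim_\Q R/\fI-\beta\rk W_m^-.
\end{equation}
The Euler class of a complex bundle of rank $r$ and weight one over $X$ is a monic polynomial $\mathsf e$ of degree $r$ in $U$. Hence
\begin{equation}\label{euler}
\dim R/\mathsf e\fI=r\beta+\dim R/\fI.
\end{equation}

\begin{prop}\label{indep}
For $K$ near 1 and $m$ large, the following hold.
\begin{enumerate}
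\item[(i)] Up to a shift in degree, $CH^*(\cU)$ is independent of $K$, $m$, the exhaustion and the polarization.
\item[(ii)] $h(\cU)$ is independent of $K$, $m$ and the exhaustion. Replacing $\Pi$ by $\Pi'$ adds $\beta$ times the index of $\Pi:{\rm im}\,\Pi'\to{\rm im}\,\Pi$.
\item[(iii)] Both are invariant under homotopies of the flow for which $\cU$ remains isolating.
\end{enumerate}
The same holds for homotopies and changes of approximation at a fixed cutoff.
\end{prop}

\begin{proof}
Item (iii) is the continuation property of the Conley index.

Suppose that $W_m'=W_m\oplus F^+\oplus F^-$ is a larger exhaustion. On $W'_m$, consider the approximate flow of $W_m$ together with the linear flow $\nabla_t\psi=\mp k_m\psi$ on $F^\pm$, for unitary connections on $F^\pm$. For large $k_m$ this satisfies (\ref{pm}). It also satisfies (\ref{test}) for sections of $W_m$, with $\pi_m\Psi$ in place of $\Psi$ on the right. The proof of Lemma \ref{galerkin} therefore applies to all convex combinations of this flow and the approximate flow of $W'_m$. By continuation and the Thom isomorphism, $CH^*$ changes by a shift, and $\fI$ is multiplied by the Euler class of $F^-$. By (\ref{euler}), $h$ is unchanged. Any two exhaustions become fiberwise independent after an arbitrarily small perturbation, and then both lie in their sum. This proves independence of the exhaustion and, by passing to subsequences, of $m$.

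Moving a finite rank bundle $F$ from $\cH^+$ to $\cH^-$ does not change the approximate flows, provided the exhaustion contains $F$. It lowers $h$ by $\beta\rk F$. A path of polarizations changes nothing, as one sees by using an exhaustion over $X\times[0,1]$. Given $\Pi'$, the family $(1-\Pi')\Pi$ is compact. So it has norm less than 1 on $\cH^+\ominus F$ for some $F$. The images of $\cH^+\ominus F$ under $1-s+s\Pi'$, for $s\in[0,1]$, define a path of polarizations ending at a subbundle of finite corank in ${\rm im}\,\Pi'$. This proves the assertions about $\Pi$.

Two cutoffs near 1 are joined by a segment of cutoffs near 1. Enlarging the space of 1-forms adds a hyperbolic linear flow with trivial action, which only shifts degrees.
\end{proof}

\section{The Spectral Flow}\label{sec5}

\begin{lm}\label{apriori}
If $(B,\lambda(\infty))$ is regular, then all trajectories with $K=1$ lie in one bounded set. The bound is uniform for nearby data and in compact families. The same holds for the interpolating flow between regular pairs $p_0<p_1$.
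\end{lm}

\begin{proof}
By Proposition \ref{compactness} there are $\rho,\delta>0$, locally uniform in the data, such that
\begin{equation}\label{gap}
\|\Psi(t)\|\geq\rho\quad\Longrightarrow\quad\int_{t-3}^{t+3}\cG^2\geq\delta\|\Psi(t)\|^2.
\end{equation}
Indeed, along a sequence of counterexamples, (\ref{energy}) shows that $\lambda=\lambda(\infty)$ on the whole interval, and the limit contradicts regularity. So stationary points have $\|\Psi\|<\rho$, and $|\cL|$ is bounded on them by (\ref{coercive}). Every trajectory accumulates at stationary points as $t\to\pm\infty$, hence $\int\cG^2\leq C$. Now (\ref{gap}) bounds $\|\Psi\|$. The coexact part of $a$ is bounded at some time in each unit interval by (\ref{coercive}), and so at all times by (\ref{energy}).

For the interpolating flow, (\ref{energy2}) bounds both $\int\cG^2$ and $\int\|\Psi\|^2\frac d{dt}\chi(\tau)$. Thus $\|\Psi\|$ is bounded at some time when $\tau\in[\frac13,\frac23]$. By (\ref{energy}), it is bounded within time 3 of the interval where this holds. At all other times (\ref{gap}) applies.
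\end{proof}

For regular $p$, define $h(p)$ by (\ref{hdef}), using a large bounded set and a fixed polarization. By Lemma \ref{apriori} and continuation, any function $\lambda(r)$ with the same value at infinity gives the same number.

\begin{prop}\label{hprops}
The function $h$ is locally constant, and $h(p_0)\leq h(p_1)$ if $p_0<p_1$. If $u_\theta:Y\to SU(n)$ is a family with $u_{\zeta\theta}=\zeta u_\theta\zeta^{-1}$ for $\zeta\in T$, then
$$h(u\cdot B,\lambda)=h(B,\lambda)+\beta\deg u.$$
\end{prop}

\begin{proof}
Local constancy follows from Lemma \ref{apriori}. The approximate interpolating flow has an attractor at $\tau=1$, with the index of $p_1$. Its dual repeller is at $\tau=0$, with the suspension of the index of $p_0$. The connecting homomorphism $CH^*(p_1)\to CH^*(p_0)$ is $R$-linear and commutes with restriction to the fixed set. On the fixed set the flow is a product with the flow of $\tau$, whose index is trivial. So the connecting homomorphism is an isomorphism there. Thus $\fI(p_1)\subset\fI(p_0)$.

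The family $u$ preserves $\mu$, and carries the flow of $B$ to that of $u\cdot B$ for every $K$. It replaces $\Pi$ by $u\Pi u^{-1}$. The relative index of these projections is the linear spectral flow from $\D$ to $u\D u^{-1}$, which is $\pm\deg u$ with a universal sign \cite{APS}. Proposition \ref{indep}(ii) gives the formula, once the sign of $\deg$ is chosen accordingly.
\end{proof}

\section{Crossing an Eigenvalue}\label{sec6}

In this section $B$ is a single connection, with $n=2$ and $B$ diagonal if $j>0$. Suppose that $\lambda_-<\lambda_0<\lambda_+$, and that $[\lambda_-,\lambda_+]$ contains no eigenvalue other than $\lambda_0$. Set $[h]=h(B,\lambda_+)-h(B,\lambda_-)$.

\begin{prop}\label{jump}
Consider the eigensections with eigenvalue $\lambda_0$.
\begin{enumerate}
\item[(i)] If $[h]\neq0$, then one of them is a limit of monopoles.
\item[(ii)] If they give only finitely many functions $|\Phi|$, or if there is a point at which none of them vanishes, then $[h]\leq2n\beta$.
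\item[(iii)] If $n=2$, $B$ is diagonal, and no singular one is a limit of monopoles, then $[h]\leq C_Y=2^{2+b+\binom b2}$.
\end{enumerate}
\end{prop}

\noindent The constant $C_Y$ does not depend on $j$.

\subsection{The Repeller}

\begin{proof}[Proof of (i) and (ii)]
Choose a smooth function $\eta$ equal to $\lambda_-$ on $[0,1]$ and to $\lambda_+$ on $[3,\infty)$, with $\eta'>0$ on $(1,3)$ and $\eta(2)=\lambda_0$. Use the flow with $K=1$ and $\lambda(r)=\eta(r/\varrho)$, for large $\varrho$. Its invariant is $h(B,\lambda_+)$.

\medskip\noindent{\bf Step 1: Two groups of stationary points.} Those with $\|\Psi\|^2\leq\varrho$ are stationary for $(B,\lambda_-)$, so $|\cL|\leq C$ on them. For the others, Proposition \ref{compactness} forces $\lambda\to\lambda_0$ as $\varrho\to\infty$, hence $\|\Psi\|^2/\varrho\to2$. By the last assertion of that proposition, they satisfy
$$\cL=\frac\varrho2\int_0^2(\lambda_0-\eta)\,dr+o(\varrho),$$
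and the integral is positive. So the trajectories with both ends in the first group form an attractor $\mathcal A$, and those with both ends in the second form the dual repeller $\cK$.

Trajectories in $\mathcal A$ have $\int\cG^2\leq2C$. By (\ref{gap}) for $(B,\lambda_-)$, their norm cannot reach a certain level independent of $\varrho$. They are therefore exactly the trajectories of $(B,\lambda_-)$.

Trajectories in $\cK$ have $\int\cG^2=o(\varrho)$. Proposition \ref{compactness} applies to them at any time when $\|\Psi\|^2\geq\varrho$, and gives $\|\Psi\|^2/\varrho\to2$. By continuity this holds at all times. Thus every point of $\cK$ has $\Psi\Psi^*/\|\Psi\|^2$ uniformly close to $\Phi\Phi^*$, for some eigensection with eigenvalue $\lambda_0$.

\medskip\noindent{\bf Step 2: The exact sequence.} The decomposition persists for the approximate flows. To see this, extend $\cL$ from the compact union of all trajectories to a continuous invariant function $f$. Choose $c_0<c_1$ between the two groups of critical values. There is $t_0$ such that $f\leq c_1$ at time 0 implies $f<c_0$ during $[t_0,2t_0]$. By Lemmas \ref{removeK} and \ref{galerkin}, the same holds for approximate trajectories, which gives the decomposition.

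We obtain an exact sequence of $R$-modules
$$CH^*(\text{all})\longrightarrow CH^*(\mathcal A)\longrightarrow CH^{*+1}(\cK).$$
As $\cK$ contains no fixed point of $S^1$, the ideals of the first two terms satisfy $\fI_+\subset\fI_-$. Their quotient is a subquotient of $CH^*(\cK)$, and
\begin{equation}\label{subquotient}
[h]=\dim\fI_-/\fI_+.
\end{equation}
If $[h]\neq0$, then $\cK$ contains a stationary point for all large $\varrho$. This proves (i).

\medskip\noindent{\bf Step 3: An Euler class.} For $y\in Y$, the value $\Psi(y)$ is an equivariant section of a bundle of rank $2n$ pulled back from $X$. Its Euler class $\mathsf e$ does not depend on $y$. Under either hypothesis of (ii), Step 1 divides $\cK$ into finitely many disjoint compact pieces, on each of which $\Psi(y)\neq0$ for a suitable $y$. These sections are continuous on $\cK$ in the $L^2$-topology by Lemma \ref{removeK}, so they extend without zeros to a neighborhood. Hence $\mathsf e$ annihilates $CH^*(\cK)$, and $\mathsf e\fI_-\subset\fI_+$. Now (ii) follows from (\ref{euler}).
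\end{proof}

\subsection{Nowhere-Vanishing Eigenspinors}

Let $n=2$. For $u,v\in S^{\rm Re}$ one has $\br\mu(u+iv),a\kt=\br\gamma(a)u,v\kt$. So $|\mu|=|u||v|$ if $u\perp v$. Let $\ell\to Y$ be a Euclidean line bundle with $\ell\otimes\C$ trivial. There are $2^b$ of these, and their flat connections $A_\ell$ are distinct points of $J$. Each eigenspinor of $S^{\rm Re}\otimes\ell$ gives a monopole with connection $A_\ell$, which we call {\bf real}. Let $V_\ell$ be the $\lambda_0$-eigenspace. The next lemma is related to the analysis of the case $\cZ=\emptyset$ in \cite{DW1,DW2}.

\begin{lm}\label{rigid}
(i) If monopoles converge to a non-singular eigenspinor as in Definition \ref{eigendef}, then all but finitely many are gauge equivalent to real ones.

(ii) Suppose that no non-zero element of $V_\ell$ has a zero. For large $\varrho$, the set $\{(A_\ell,\zeta\Psi):\zeta\in S^1,\ \Psi\in V_\ell,\ \|\Psi\|^2=2\varrho\}$ is a non-degenerate critical manifold of $\cL$, for $K=1$ and fixed $\theta$.
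\end{lm}

\begin{proof}
(i) Let $\Phi_i=\e_i\Psi_i$. The complex quadratic form $|u|^2-|v|^2+2i\br u,v\kt$ is nowhere zero on $\Phi_i$. The local gauges that make it positive differ by signs, and so define a bundle $\ell$. In these gauges $\Phi_i=u+iv$ with $u\perp v$, $|u|\geq c$, and $v\to0$ uniformly. Write the connection as $A=A_\ell+ia$.

Apply (\ref{W3}) to $\Phi_i$ and pair with $iv$. Since $\mathcal R$ is real and $\br u,\nabla v\kt=-\br\nabla u,v\kt$,
\begin{equation}\label{imag}
\int|\nabla v|^2+|a|^2|v|^2-2\sum_ka_k\br\nabla_ku,v\kt+\e_i^{-2}|u|^2|v|^2\ \leq\ C\int|v|^2.
\end{equation}
The imaginary part of the Dirac equation is $\gamma(a)u=(\lambda_i-\D_{A_\ell})v$, so $|a|\leq C(|\nabla v|+|v|)$. Also $|\nabla u|\leq|\nabla_A\Phi_i|+|a||v|$. For large $i$, (\ref{imag}) therefore gives
\begin{equation}\label{imag2}
\int|\nabla v|^2+\e_i^{-2}|v|^2\leq C\int|\nabla_A\Phi_i|^2|v|^2.
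\end{equation}
The function $f=|\Phi_i|^2-|\Phi|^2$ satisfies $|f|\leq\delta_i$ for some positive $\delta_i\to0$. It also satisfies $\Delta f\geq2|\nabla_A\Phi_i|^2-C$, because $|\Phi|^2$ is smooth. Multiply by $(f+2\delta_i)|v|^2$ and integrate by parts:
$$2\delta_i\int|\nabla_A\Phi_i|^2|v|^2\leq\int C\delta_i|v|^2-|df|^2|v|^2+6\delta_i|df||v||\nabla v|\leq\int C\delta_i|v|^2+9\delta_i^2|\nabla v|^2.$$
With (\ref{imag2}) this forces $v=0$, and then $a=0$.

(ii) By gauge invariance, a null vector $(\dot a,\dot u+i\dot v)$ of the Hessian solves the full linearized equations. The real part of the spinor equation is
$$(\D_{A_\ell}-\lambda_0)\dot u=2\lambda'(2\varrho)\br\Psi,\dot u\kt_{L^2}\Psi.$$
Pairing with $\Psi$ shows that $\dot u\in V_\ell$ and $\dot u\perp\Psi$. After adding an infinitesimal gauge transformation, we may assume that $\dot v\perp\Psi$ pointwise. The remaining equations are
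$$\gamma(\dot a)\Psi=(\lambda_0-\D_{A_\ell})\dot v,\qquad\star d\dot a+\br\gamma(\cdot)\Psi,\dot v\kt=0.$$
Linearizing (\ref{W3}) and pairing with $i\dot v$ gives
$$\int|\nabla\dot v|^2-2\sum_k\dot a_k\br\nabla_k\Psi,\dot v\kt+|\Psi|^2|\dot v|^2\leq C\int|\dot v|^2.$$
Here $|\dot a||\nabla\Psi|\leq C|\dot a||\Psi|\leq C(|\nabla\dot v|+|\dot v|)$ and $|\Psi|^2\geq c\varrho$. So $\dot v=0$ and $\dot a=0$. The original 1-form was coclosed, so the gauge transformation is constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{jump}(iii)]
Every unit vector of $V_\ell$ is a limit of real monopoles. By hypothesis it has no zero, so $\dim V_\ell\leq4$. By Proposition \ref{compactness} and Lemma \ref{rigid}(i), the stationary points in $\cK$ are all real for large $\varrho$. They have equal values of $\cL$, so $\cK$ contains nothing else. Thus
$$\cK/S^1=\bigsqcup_\ell\big(S^{2j+1}\times_T\mathbb P(V_\ell)\big)\times(S^1)^{\binom b2},$$
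where the last factor is the fiber of $\widehat J\to J$.

To compute the index of the component over $A_\ell$, we may restrict to a neighborhood of $A_\ell$ in $J$. By Proposition \ref{indep}(i), we may then take $K$ to be a spectral projection with $a$ in its range, and use the spectral subspaces of $\D_{A_\ell}$ for the polarization and exhaustion. These contain the component.

We claim that on a fixed small neighborhood, the restriction of $\cL$ to these subspaces has this component as its only critical set, and that it is non-degenerate. The gradient of $\cL$ is $L_0x+c(x)$, where $L_0=\star d\oplus\D_{A_\ell}$ and $c:L^{1,2}\to L^2$ is smooth and compact. The gradient of the restriction is $L_0x+\pi c(x)$, with $\pi\to1$ strongly. Its critical points are bounded in $L^{1,2}$: by (\ref{coercive}) as $K\to1$, and directly as $m\to\infty$ for fixed $K$. By the equation, they converge to $\cK$ in $L^{1,2}$. If the claim failed, their normalized displacements from $\cK$, or normalized null vectors normal to $\cK$, would converge to a non-zero null vector of the Hessian normal to $\cK$. This contradicts Lemma \ref{rigid}(ii).

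At fixed $K$, multiply the term $i(K\alpha)\Psi$ in (\ref{flow}) by $s\in[0,1]$. The function $\cL$ still decreases strictly off its critical set, so the neighborhood stays isolating. For $s=0$ the approximate flow is the lift of the gradient flow of the restriction of $\cL$. It is normally hyperbolic along $\cK$, and $\cK$ is its entire invariant set in the neighborhood. So the index of each component is a Thom space, and $CH^*(\cK)$ is the cohomology of $\cK/S^1$ with coefficients in a local system of rank one.

The space $S^{2j+1}\times_T\mathbb P(V_\ell)$ has the double cover $S^{2j+1}\times_TS(V_\ell)$. Since $T$ acts on $V_\ell$ as a complex structure, this cover is an $S^{2j+1}$-bundle over a point or over $S^2$. Its cohomology with coefficients in any rank one local system has dimension at most 4. Hence $\dim CH^*(\cK)\leq C_Y$, and (\ref{subquotient}) completes the proof.
\end{proof}

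\section{Families of Gauge Transformations}\label{sec7}

In this section a {\bf family} is a smooth map $\theta\mapsto u_\theta$ from $S^{2j+1}$ to $SU(2)$-valued functions, with $u_{\zeta\theta}=\zeta u_\theta\zeta^{-1}$.

\begin{prop}\label{gauge}
There is a universal $c_0>0$ with the following property. For every $(Y,g)$, every $j$, and all sufficiently large $\Lambda$, there is a family on $Y$ with
$$\sup|du_\theta|\leq\Lambda\qquad\text{and}\qquad\deg u\geq c_0\Vol(Y)\Lambda^3.$$
\end{prop}

\begin{proof}
{\bf Step 1: One family.} Families with compact support in the open unit cube are sections of a bundle of groups over $\CP^j$, whose fiber has the weak homotopy type of $\Omega^3S^3$. Begin with a map of degree 1 over a point, and extend cell by cell. The obstruction over the cell of dimension $2k$ lies in $\pi_{2k+2}(S^3)$, which is finite by Serre's theorem. Replacing the section by its pointwise $N$-th power multiplies both the obstruction and the degree by $N$. So there is a family of some degree $d>0$.

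\medskip\noindent{\bf Step 2: Confining its large derivatives.} There is a compactly supported map $u_*$ of degree $d$ on the cube with $|du_*|\leq C_0d^{1/3}$, for a universal $C_0$: use $d$ rescaled copies of one map. Let $s$ be a linear functional of norm one on $\C^{j+1}$. The set $\{|s|\geq\frac12\}$ projects to a disk in $\CP^j$. After a homotopy, the family therefore consists of conjugates of $u_*$ on this set. Choose $L_j\geq1$ such that now $|du_\theta|\leq L_jC_0d^{1/3}$ for all $\theta$.

Precompose with unitary maps, and with the equivariant map that stretches the coordinate $s$ and then normalizes. For every $s$ and every $\delta>0$, this gives a family $u^s$ of degree $d$ with
$$|du^s_\theta|\leq L_jC_0d^{1/3}\ \text{ for all }\theta,\qquad|du^s_\theta|\leq C_0d^{1/3}\ \text{ if }|s(\theta)|\geq\delta.$$
The constant $L_j$ is independent of $s$ and $\delta$.

\medskip\noindent{\bf Step 3: An elastic grid.} Choose a positive integer $r\geq jL_j$, and functionals $s_\nu$ indexed by $\nu\in\{1,\dots,r\}^3$, any $j+1$ of which are independent. For small $\delta$, each $\theta$ satisfies $|s_\nu(\theta)|<2\delta$ for at most $j$ indices. Let $\chi_\nu:S^{2j+1}\to[0,1]$ be invariant, supported where $|s_\nu|<2\delta$, and equal to 1 where $|s_\nu|\leq\delta$.

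On the $k$-th coordinate axis, lay out $r$ consecutive intervals, the $m$-th of length
$$1+L_j\sum_{\nu:\,\nu_k=m}\chi_\nu(\theta).$$
Their total length is at most $r+jL_j\leq2r$. Their products are $r^3$ boxes in $[0,2r]^3$ that vary smoothly with $\theta$. All sides of the box with index $\nu$ have length at least 1, and length at least $L_j$ when $|s_\nu(\theta)|\leq\delta$. Place $u^{s_\nu}$ in this box by an affine map, and extend by the identity. The result has degree $d_1=dr^3$ and derivative at most $C_0d^{1/3}$. Rescaled to the unit cube, its derivative is at most $2C_0d_1^{1/3}$.

\medskip\noindent{\bf Step 4: Packing.} Let $\rho=4C_0d_1^{1/3}/\Lambda$. For large $\Lambda$, the manifold $Y$ contains at least $\frac12\Vol(Y)\rho^{-3}$ disjoint, nearly isometric, positively oriented copies of the cube of side $\rho$. Place the family of Step 3 in each. The total degree is at least $\Vol(Y)\Lambda^3/(128C_0^3)$.
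\end{proof}

\section{Proofs of the Main Results}\label{sec8}

\begin{proof}[Proof of Theorem \ref{maina}]
Take $j=0$ and set $\SF=\lfloor h/\beta\rfloor$. Properties (i)--(iii) follow from Proposition \ref{hprops}. If a path from $B$ to $u\cdot B$ admits no Fueter section, then $\SF(\cdot,0)$ is constant along it, so $\deg u=0$.
\end{proof}

For the remaining results, let $I$ be an interval containing finitely many eigenvalues. Choose regular values $\lambda'<\lambda''$ in $I$ with $\lambda''-\lambda'\geq\frac12|I|$. One has $|\D_{u\cdot B}-\D_B|\leq C(|du|+|B|)$ with $C$ universal. If $|I|$ is large, depending on $(Y,g,B,j)$, Proposition \ref{gauge} therefore gives a family with values in $SU(2)\subset SU(n)$ such that
$$(u\cdot B,\lambda')<(B,\lambda'')\qquad\text{and}\qquad\deg u\geq c_1\Vol(Y)|I|^3.$$
Here $c_1$ is universal. By Proposition \ref{hprops},
\begin{equation}\label{total}
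\sum_{\lambda_0\in(\lambda',\lambda'')}[h]\ =\ h(B,\lambda'')-h(B,\lambda')\ \geq\ \beta\,c_1\Vol(Y)|I|^3,
\end{equation}
where the sum is over eigenvalues.

\begin{proof}[Proof of Theorem \ref{mainb}]
We may assume that $N(I)$ is finite. Take $j=0$. By Proposition \ref{jump}(ii), each term in (\ref{total}) is at most $2n\beta$. So at least $\frac{c_1}{2n}\Vol(Y)|I|^3$ terms are non-zero. Each of these gives a limit of monopoles by Proposition \ref{jump}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainc}]
Fix $j$ and let $I=[s_0\Lambda,s_1\Lambda]$. We may assume that $N_{\rm sing}(I)$ is finite. A non-singular eigenspinor is a classical one for one of finitely many spin structures. By Weyl's law, these give at most $C_1\Lambda^3$ eigenvalues in $I$, where $C_1$ is independent of $j$ and $\Lambda$. In particular (\ref{total}) applies.

By Remark \ref{taubesrem}, some point of $Y$ lies outside all of the finitely many singular sets. So by Proposition \ref{jump}(ii), an eigenvalue with a singular eigenspinor contributes at most $4\beta$. By Proposition \ref{jump}(iii), any other eigenvalue contributes at most $C_Y$. Dividing (\ref{total}) by $\beta\geq j+1$ gives
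$$4N_{\rm sing}(I)+\frac{C_YC_1\Lambda^3}{j+1}\ \geq\ c_1\Vol(Y)(s_1-s_0)^3\Lambda^3.$$
Let $\Lambda\to\infty$, and then $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maind}]
Hermann \cite{Her} proved that, for a fixed spin structure on a closed connected 3-manifold, the metrics for which no non-harmonic eigenspinor has a zero are residual in each conformal class. Intersect these sets over the finitely many spin structures. For such a metric, a singular $\Z_2$-eigenspinor with $\lambda\neq0$ is not classical, and so it is branched. Apply Theorem \ref{mainc} to the product connection with $[s_0,s_1]=[\frac12,1]$.
\end{proof}

\end{document}
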